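\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\title{Boundary twists and extensions of surface group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{abstract}
We prove that every orientation-preserving smooth action on the circle of a closed surface group of genus $h\geq 2$ extends to a smooth action on the disk.
If $h\geq 180$, it also extends over the compact surface of genus $g$ with one boundary component, for every $g\geq 2$.
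Such extensions were known to exist in general only after adding an uncontrolled number of handles to the surface group.
The results answer questions of Mann and Tshishiku on lifts of Fuchsian actions and on actions with maximal Euler number.
We also give a necessary and sufficient condition for extending a surface group action from the boundary of a manifold in a class that contains balls, handlebodies and cylinders.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma_h$ be the fundamental group of the closed oriented surface of genus $h$, and let $M$ be a compact manifold.
An action of $\Gamma_h$ on $\partial M$ is the same thing as a flat $\partial M$-bundle over this surface.
The action extends to $M$ exactly when this bundle bounds a flat $M$-bundle.
Continuous actions on the circle extend to the disk by coning.
The smooth problem is different: Ghys \cite{Gh} proved that the restriction $\Diff_0(D^2)\to\Diff_0(S^1)$ has no group-theoretic section.

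The known general result for surface groups requires a change of the group.
A {\it stabilization} of an action of $\Gamma_h$ is its composite with the map $\Gamma_{h+k}\to\Gamma_h$ that collapses $k$ handles.
Let $\Sigma_{g,1}$ be the compact oriented surface of genus $g$ with one boundary component.

\begin{thm}[Bowden \cite{Bo}]\label{bowden}
Let $g=0$ or $g\geq 3$.
Every homomorphism $\Gamma_h\to\Diff_0(S^1)$ has a stabilization which extends to an action on $\Sigma_{g,1}$.
\end{thm}

Mann and Tshishiku \cite[\S 2.1]{MT} raised the following problems about what happens without stabilization.

\begin{enumerate}[(A)]
\item If $k>1$ divides $2h-2$, a Fuchsian action of $\Gamma_h$ lifts to the $k$-fold cover of the circle. Does the lifted action extend smoothly to the disk? Does a Fuchsian action have exotic extensions, different from the one by M\"obius transformations?
\item Is there an action with maximal Euler number which extends to $\Sigma_{g,1}$ with $g\geq1$, even by homeomorphisms? Stabilized actions are never maximal.
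\item How much stabilization is needed to extend a given action to $\Sigma_{g,1}$?
\end{enumerate}

Our first result answers the extension question in (A), for all actions at once.
Its proof also produces exotic extensions (Remark \ref{exotic}).

\begin{thm}\label{main1}
For $h\geq 2$, every homomorphism $\Gamma_h\to\Diff_0(S^1)$ extends to a homomorphism $\Gamma_h\to\Diff_0(D^2)$.
\end{thm}

This is a special case of a criterion valid in all dimensions.
A homomorphism $\rho:\Gamma_h\to\Diff_0(\partial M)$ determines a class $e(\rho)\in\pi_1\Diff_0(\partial M)$, which for the circle is the Euler number.
Twisting a collar by this loop gives a mapping class $t_\rho$ of $M$ relative to the boundary.
We call $M$ {\it displaceable} if each compact subset of $\Int M$ can be moved off itself by a compactly supported isotopy.

\begin{thm}\label{main2}
Let $M$ be a compact connected manifold with non-empty boundary, $\dim M\geq2$, and let $\rho:\Gamma_h\to\Diff_0(\partial M)$ be a homomorphism with $h\geq2$.
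\begin{enumerate}[(a)]
\item If $e(\rho)=0$, then $\rho$ extends to a homomorphism $\Gamma_h\to\Diff_0(M)$.
\item If $M$ is displaceable, then $\rho$ extends to a homomorphism $\Gamma_h\to\Diff_0(M)$ if and only if $t_\rho$ is trivial.
\end{enumerate}
\end{thm}

For $g\geq 1$, an action on the circle with non-zero Euler number never extends to $\Diff_0(\Sigma_{g,1})$ \cite[\S 2.1]{MT}.
Non-trivial mapping classes must therefore be used in the next result.

\begin{thm}\label{main3}
For $g\geq 2$ and $h\geq 180$, every homomorphism $\Gamma_h\to\Diff_0(S^1)$ extends to a smooth action of $\Gamma_h$ on $\Sigma_{g,1}$.
\end{thm}

This applies to Fuchsian actions, so the answer to (B) is yes.
As for (C), when $g\geq2$ no stabilization is needed for $h\geq180$, and for smaller $h$ it is enough to stabilize up to genus $180$.
We do not decide whether stabilization is ever necessary when $g\geq 2$ and $2\leq h<180$, and we do not treat $h=1$ without stabilization.

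The method has parallels in Hayano's work on sections of broken Lefschetz fibrations \cite{H}.
There the lifts of the monodromies are not required to satisfy the closing relation.
It suffices that their product becomes a power of the boundary twist on a simpler surface, and the exponent then gives the normal Euler number of a section \cite[Lemma 4.1]{H}.
Hayano also varies a section by winding part of it repeatedly around a loop.
In the same way, we lift the generators of $\Gamma_h$ so that the relator becomes a boundary twist.
We then wind this twist around a loop of the base until its support reaches a region where it can be cancelled.

\begin{rem}
The cancellation uses the displacement technique of Burago, Ivanov and Polterovich \cite{BIP}.
Twists and displacements were used by Calegari \cite{Ca} and Mann \cite{Ma} to construct actions with large Euler numbers.
At the level of mapping classes, the factorizations in section \ref{higher} are modelled on those of Baykur, Korkmaz and Monden \cite{BKM}, who computed the commutator length of powers of the boundary twist.
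What is needed here is to realize such factorizations by diffeomorphisms with no additional commutator.
This does not follow from the perfectness of identity components, which for closed surfaces of positive genus are not even uniformly perfect \cite{BHW}.
\end{rem}

Section \ref{pre} defines boundary twists and collects some lemmas on commutators.
Theorems \ref{main1} and \ref{main2} are proved in section \ref{disk}.
In section \ref{higher} we factorize boundary twists of $\Sigma_{g,1}$ and deduce Theorem \ref{main3}.

\section{Preliminaries}\label{pre}

All diffeomorphisms are $C^\infty$.
We put $[f,f']=ff'f^{-1}f'^{-1}$ and
\[
\Gamma_h=\langle a_1,b_1,\ldots,a_h,b_h\mid [a_1,b_1]\cdots[a_h,b_h]\rangle.
\]
A diffeomorphism is {\it supported in} an open set $U$ if its support is a compact subset of $U$.
These form the group $\Diff_c(U)$.
The subgroup of elements isotopic to the identity through a compactly supported isotopy is $\Diff_c(U)_0$.

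\subsection{Boundary twists}

Fix a collar $\partial M\times[0,4]\subset M$ in which the boundary is $\partial M\times\{4\}$.
For $0<s\leq 4$ we put
\[
U_s=M\setminus(\partial M\times[s,4]).
\]
Rescaling the collar identifies each $U_s$ with $\Int M$.
A smooth loop $(\kappa^s)_{s\in[0,4]}$ in $\Diff_0(\partial M)$, equal to $\id$ near both ends, defines the {\it boundary twist} $(z,s)\mapsto(\kappa^s(z),s)$.
Its class in $\pi_0\Diff_c(\Int M)$ depends only on the homotopy class of the loop.
Up to sign, this construction is the connecting map of the fibration given by restricting diffeomorphisms to $\partial M$.
So the twist is isotopically trivial if the loop is the restriction of a loop in $\Diff_0(M)$.

\begin{defn}
For $\rho:\Gamma_h\to\Diff_0(\partial M)$, choose smooth paths $\alpha_i^s,\beta_i^s$ which equal $\id$ for $s\leq2$ and equal $\rho(a_i),\rho(b_i)$ for $s\geq 3$.
We denote by $e(\rho)$ the class of the loop $s\mapsto\prod_i[\alpha_i^s,\beta_i^s]$, and by $t_\rho\in\pi_0\Diff_c(\Int M)$ the class of its boundary twist.
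\end{defn}

These classes do not depend on the paths, since the fundamental group of a connected group is central in its universal cover.
For actions on the circle with $h\geq1$, the Milnor--Wood inequality \cite{Wo} says that $|e(\rho)|\leq 2h-2$.

A diffeomorphism supported in an oriented open annulus is isotopic there to a unique power of the right-handed Dehn twist.
We call the exponent its {\it twist number}.
We also recall that $\Diff_c(\R^2)=\Diff_c(\R^2)_0$ \cite{Sm}.

\subsection{Commutators}

If $u$ and $v$ both commute with $A$ and $B$, then
\begin{equation}\label{merge}
[Au,Bv]=[A,B][u,v]=[u,v][A,B].
\end{equation}
This applies whenever $A$ and $B$ are the identity on an open set in which $u$ and $v$ are supported.

\begin{lem}[{Burago--Ivanov--Polterovich \cite[Theorem 1.18]{BIP}}]\label{bip}
Let $U$ be $\R^2$, or the product of a closed manifold with $\R$.
Every element of $\Diff_c(U)_0$ is a product of two commutators in this group.
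\end{lem}

For disconnected $U$, the statement follows from the connected case and \eqref{merge}.
The next lemma describes the winding of a defect around a loop of the base.

\begin{lem}\label{drag}
Suppose that $W[A,B]=K$ in a group.
Put $C=WA$, $K_j=C^jKC^{-j}$ and $B^{(j)}=K_{j-1}\cdots K_1K_0B$.
Then $W[A,B^{(j)}]=K_j$ for all $j\geq 1$.
\end{lem}

\noindent{\it (Proof)}:
We have $W[A,KB]=CKC^{-1}\cdot W[A,B]\cdot K^{-1}=CKC^{-1}$.
Since $W$ and $A$ are unchanged, this step can be repeated. \hfill$\square$

\medskip

By a {\it piece} we mean a diffeomorphism of a surface supported in a specified open disk or open annulus.

\begin{lem}\label{count}
Let $S$ be an oriented surface and let $f\in\Diff_c(S)$ be a product of $r$ pieces.
Suppose that the annular pieces can be divided into families so that, in each family, the cores are isotopic in $S$ and the twist numbers add up to zero.
Then $f$ is a product of $4r$ commutators in $\Diff_c(S)$.
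\end{lem}

\noindent{\it (Proof)}:
For each family fix a diffeomorphism $\tau$ which is a right-handed Dehn twist along one of its cores.
By Lemma \ref{bip}, a piece in this family with twist number $m$ is a product of two commutators and a conjugate of $\tau^m$.
Hence it is a product of three commutators and $\tau^m$.
A piece supported in a disk is a product of two commutators.
Move all the commutators to the left by conjugating them.
Then sort the remaining powers by family, at the cost of at most one commutator for each power.
The sorted powers cancel. \hfill$\square$

\medskip

We also need a standard covering argument (compare \cite{Ba}).

\begin{lem}\label{cover}
Let $u_1\cdots u_l=1$ in a group $G$, and let $k\geq1$.
Then $u_1^k\cdots u_l^k$ is a product of $(k-1)/2$ commutators in $G$ if $l=3$ and $k$ is odd, and of $k-1$ commutators if $l=4$.
\end{lem}

\noindent{\it (Proof)}:
We may assume that the $u_i$ are the standard boundary loops of a sphere with $l$ holes.
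Take the $\Z/k\Z$-cover in which they map to $(1,1,-2)$ or $(1,-1,1,-1)$, respectively.
It has $l$ boundary components, so its genus is $(k-1)/2$ or $k-1$.
Lift the $l$ arcs joining the base point to the boundary, all starting from the same point.
A regular neighborhood of these lifts and of the boundary is planar.
Its remaining boundary curve represents $u_1^k\cdots u_l^k$ and bounds a subsurface of the stated genus. \hfill$\square$

\section{Extensions over the disk}\label{disk}

We first move the boundary twist into a region where all the handles but one act trivially.

\begin{lem}\label{collar}
For every $\rho:\Gamma_h\to\Diff_0(\partial M)$, there exist $A_i,B_i\in\Diff_0(M)$ restricting to $\rho(a_i),\rho(b_i)$ and satisfying the following conditions:
\begin{enumerate}[(1)]
\item $A_i$ and $B_i$ are the identity on $U_2$ for $i<h$, and on $U_1$ for $i=h$;
\item $k=[A_1,B_1]\cdots[A_h,B_h]$ is supported in $\partial M\times(1,2)$ and is the boundary twist of a loop representing $e(\rho)$.
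\end{enumerate}
\end{lem}

\noindent{\it (Proof)}:
Take a diffeomorphism $\psi$ of $[0,4]$ which is the identity on $[0,1]$ and satisfies $\psi(s)<s$ for $1<s<4$.
On the collar we put
\begin{align*}
A_i(z,s)&=(\alpha_i^s(z),s), & B_i(z,s)&=(\beta_i^s(z),s)\qquad(i<h),\\
A_h(z,s)&=(\alpha_h^s(z),\psi(s)), & B(z,s)&=(\beta_h^s(z),s),
\end{align*}
and we extend these maps by the identity.
Let $W=\prod_{i<h}[A_i,B_i]$.
The map $K=W[A_h,B]$ preserves each level of the collar.
On the level $s$ it acts by
\[
K^s=\prod_{i<h}[\alpha_i^s,\beta_i^s]\cdot\alpha_h^{\sigma}\beta_h^{\sigma}(\alpha_h^{\sigma})^{-1}(\beta_h^s)^{-1},
\qquad\text{where }\sigma=\psi^{-1}(s)\geq s.
\]
This is the identity for $s\leq\psi(2)$.
It is also the identity for $s\geq3$, because $\rho$ is a homomorphism.
Deforming $\sigma$ linearly to $s$ shows that the loop $K^s$ represents $e(\rho)$.

Now apply Lemma \ref{drag}.
The map $C=WA_h$ carries the level $s$ to the level $\psi(s)$ by an element of $\Diff_0(\partial M)$ depending continuously on $s$.
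So $K_j$ is again the boundary twist of a loop representing $e(\rho)$, and its support lies between the levels $\psi^{j+1}(2)$ and $\psi^j(3)$.
Both numbers are greater than $1$ and tend to $1$.
Choose $j$ with $\psi^j(3)<2$ and put $B_h=B^{(j)}$. \hfill$\square$

\medskip

\noindent{\it (Proof of Theorem \ref{main2})}:
If $\rho$ extends to $\Diff_0(M)$, the paths defining $e(\rho)$ can be taken to be restrictions of paths in $\Diff_0(M)$.
Then $e(\rho)$ comes from a loop in $\Diff_0(M)$, so $t_\rho$ is trivial.

For the existence statements, take $A_i,B_i$ and $k$ as in Lemma \ref{collar}.
It suffices to find $x,y,u,v\in\Diff_0(M)$, with $x,y$ supported in $U_2$ and $u,v$ supported in $U_1$, such that
\begin{equation}\label{goal}
k\,[u,v]=[y,x].
\end{equation}
Indeed, since $h\geq2$, we can replace $(A_1,B_1)$ by $(A_1x,B_1y)$ and $(A_h,B_h)$ by $(A_hu,B_hv)$.
By \eqref{merge}, the product of commutators becomes $[x,y]\,k\,[u,v]=1$.

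Choose open intervals $J_0>J_1>J_2>J_3$ with disjoint closures.
We require that $k$ is supported in $\partial M\times J_0$, that $\overline{J_0}\subset(1,2)$, and that the other closures lie in $(0,1)$.
Let $x=\id\times\xi$, where $\xi\in\Diff_c((0,2))$ maps $J_i$ onto $J_{i+1}$ for $i=0,1,2$.
For maps $f_i$ supported in $\partial M\times J_0$, we write
\[
(f_0,f_1,f_2,f_3)=\prod_{i=0}^3x^if_ix^{-i}.
\]
Given $c_1,c_2\in\Diff_c(\partial M\times J_0)_0$, put $y=(k,\,c_1k,\,c_2c_1k,\,1)$.
Conjugation by $x$ shifts the entries of $y$ one place to the right, so
\begin{equation}\label{tuple}
[y,x]=\bigl(k,\ c_1,\ c_2,\ k^{-1}(c_2c_1)^{-1}\bigr).
\end{equation}

In case (a), $k$ lies in $\Diff_c(\partial M\times J_0)_0$.
By Lemma \ref{bip}, we can choose commutators $c_1,c_2$ in this group with $c_2c_1=k^{-1}$.
Then $(1,c_1,c_2,1)$ is a single commutator of maps supported in $U_1$, by \eqref{merge}.
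This proves \eqref{goal}.

In case (b), assume that $t_\rho$ is trivial.
Write $J_3=(s_0,s_1)$ and put $u_0=x^3k^{-1}x^{-3}$.
Choose $s\in J_3$ so that $u_0$ is supported in $U_s$.
Since $t_\rho$ is trivial, $u_0$ lies in $\Diff_c(U_s)_0$.
Since $M$ is displaceable, some $v_0\in\Diff_c(U_{s_1})_0$ maps $U_s$ into $\partial M\times(s,s_1)$.
Therefore $v_0u_0^{-1}v_0^{-1}=x^3dx^{-3}$ for some $d\in\Diff_c(\partial M\times J_0)_0$, and
\[
[u_0,v_0]=(1,1,1,k^{-1}d).
\]
By Lemma \ref{bip}, choose commutators $c_1,c_2$ with $c_2c_1=d^{-1}$.
Then \eqref{tuple} reads
\[
[y,x]=k\cdot(xc_1x^{-1})\cdot(x^2c_2x^{-2})\cdot[u_0,v_0].
\]
The last three factors are commutators of maps supported in $\partial M\times J_1$, $\partial M\times J_2$ and $U_{s_1}$, respectively.
These are disjoint subsets of $U_1$, so the product of the three factors is a single commutator $[u,v]$.
In both cases $x,y,u,v$ are isotopic to the identity.
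This proves \eqref{goal} and Theorem \ref{main2}. \hfill$\square$

\medskip

\noindent{\it (Proof of Theorem \ref{main1})}:
The disk is displaceable and $\pi_0\Diff_c(\R^2)$ is trivial.
So Theorem \ref{main2} (b) applies to every $\rho$. \hfill$\square$

\begin{rem}\label{exotic}
In the action just constructed, $a_h$ fixes every point of the collar between $J_1$ and the level $1$.
The M\"obius extension of a Fuchsian action is free on the open disk.
Hence these two extensions of a Fuchsian action are not topologically conjugate.
\end{rem}

\begin{cor}
Let $h\geq2$.
\begin{enumerate}[(1)]
\item Any two homomorphisms $\Gamma_h\to\Diff_0(S^1)$ with the same Euler number are the two boundary actions of a smooth action on $S^1\times[0,1]$.
\item If $H$ is an orientable $3$-dimensional handlebody, every homomorphism $\Gamma_h\to\Diff_0(\partial H)$ extends to $\Diff_0(H)$.
\end{enumerate}
\end{cor}

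\noindent{\it (Proof)}:
Both interiors are products with $\R$, so both manifolds are displaceable.
In (1), $e(\rho)$ comes from a loop of rotations of the annulus.
In (2), the group $\pi_1\Diff_0(\partial H)$ is trivial if the genus is at least $2$, and is otherwise generated by loops of rotations which extend to $H$ \cite{EE,Sm}.
So $t_\rho$ is trivial in each case. \hfill$\square$

\section{Extensions over surfaces of higher genus}\label{higher}

The main step in the proof of Theorem \ref{main3} is the following factorization.

\begin{prop}\label{factor}
Let $g\geq2$, $h\geq180$ and $1\leq N\leq 2h-2$, and put $S=\Int\Sigma_{g,1}$.
There exist an open collar $E$ of the end of $S$ and $A_i',B_i'\in\Diff_c(S)$ satisfying the following conditions:
\begin{enumerate}[(1)]
\item $[A_1',B_1']\cdots[A_h',B_h']$ is supported in $E$ and has twist number $-N$;
\item $A_1',B_1',A_2',B_2'$ are the identity on $E$.
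\end{enumerate}
\end{prop}

\noindent{\it (Proof)}:
We start from an exact relation among linear twists of a sphere with four holes.
We regroup it into maps supported in pairs of pants, and then cancel these maps using two commutators.

\medskip

\noindent{\it Step 1: The linear model.}
Replace each of the four points of $\frac12\Z^2/\Z^2\subset\R^2/\Z^2$ by its circle of directions, and take the quotient by $\pm1$.
The result is a sphere $P$ with four boundary circles $\delta_0,\ldots,\delta_3$, where $\delta_0$ lies over the origin.
For a primitive vector $v\in\Z^2$, the linear map
\[
S_v(w)=w+2\det(v,w)\,v
\]
induces a diffeomorphism of $P$ preserving each $\delta_j$.
It fixes two disjoint arcs pointwise.
One is the image $\gamma_v$ of the segment from $0$ to $v/2$.
The other, $\gamma_v'$, joins the remaining two boundary circles.
Their complement in $\Int P$ is an open annulus, on which $S_v$ makes one full twist.
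We orient $P$ so that these twists are right-handed.
Multiplying matrices gives $S_{(1,0)}S_{(0,1)}S_{(1,1)}=-I$, which acts trivially on $P$.

Embed $P$ in $S$ so that $\delta_0$ is parallel to the end and $\delta_1\cup\delta_2\cup\delta_3$ bounds a connected surface of genus $g-2$.
Let $L$ be the union of $P$ with four thin open outer collars.
Then $S\setminus\overline L$ has two components: a collar $E$ of the end, and a surface $Q$ of genus $g-2$.
Extend $S_{(1,0)}$ and $S_{(0,1)}$ to $X,Y\in\Diff_c(L)$, and let $G$ be the group they generate.

If $N$ is odd, we put $l=3$ and
\[
(F_1,F_2,F_3)=\bigl(X^N,\ Y^N,\ (XY)^{-N}\bigr).
\]
If $N$ is even, we put $l=4$ and
\[
(F_1,F_2,F_3,F_4)=\bigl(X^N,\ (YX)^{-N/2},\ Y^N,\ (XY)^{-N/2}\bigr).
\]
Then $F_i|_P=S_{v_i}^{n_i}$, where the vectors and exponents are as follows:
\[
\begin{array}{c|c|c}
 & v_1,\ldots,v_l & n_1,\ldots,n_l\\ \hline
N\text{ odd} & (1,0),\ (0,1),\ (1,1) & N,\ N,\ N\\
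N\text{ even} & (1,0),\ (-1,1),\ (0,1),\ (1,1) & N,\ N/2,\ N,\ N/2
\end{array}
\]
Write $\gamma_i=\gamma_{v_i}$ and $\gamma_i'=\gamma_{v_i}'$, and let $\delta_{j(i)}\neq\delta_0$ be the circle on which $\gamma_i$ ends.
With indices taken modulo $l$, the arcs $\gamma_i$ and $\gamma_{i+1}$ are disjoint and $j(i)\neq j(i+1)$.
Moreover,
\begin{equation}\label{sumn}
\sum_{i:\,j(i)=j}n_i=N\qquad(j=1,2,3).
\end{equation}

Apply Lemma \ref{cover} to the relation $X\cdot Y\cdot(XY)^{-1}=1$ if $N$ is odd, and to $X^2\cdot(YX)^{-1}\cdot Y^2\cdot(XY)^{-1}=1$ if $N$ is even.
It shows that $F=F_1\cdots F_l$ is a product of $\lfloor(N-1)/2\rfloor\leq h-2$ commutators in $G$.
Adding trivial commutators if necessary, we write
\[
F=W_0[A,B],
\]
where $A,B\in G$ and $W_0$ is a product of $h-3$ commutators in $G$.

\medskip

\noindent{\it Step 2: A contraction toward the end.}
Near $\delta_0$, the surface $P$ has polar coordinates $(\theta,r)$ with $r\geq0$.
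Extend them over $-2<r\leq0$ so that $E=\{-2<r<-1\}$.
We denote by $Z(t)$ the annulus $\{-2<r<t\}$.
Every element of $G$ is the identity on $E$ and preserves $Z(0)$.
For small $r\geq0$ it has the form
\begin{equation}\label{polar}
(\theta,r)\mapsto(f(\theta),\,r\,u(\theta)),
\end{equation}
so it commutes with dilations there.

Put $B^*=ABA^{-1}$.
Choose $\lambda\geq1$ so that $A$, $B^*$, $W_0$, $F$ and their inverses multiply small positive $r$ by factors between $1/\lambda$ and $\lambda$.
Put $\Lambda=2\lambda^3$ and $\mu=2\lambda^6$.
Take $r_0>0$ small, and then $r_1>0$ much smaller than $r_0$, depending on $\lambda$.
Let $D(\theta,r)=(\theta,\phi(r))$, where $\phi$ is an increasing diffeomorphism with the following properties:
\begin{itemize}
\item $\phi(r)=r$ near $-2$ and for $r\geq2r_0$;
\item $\phi(r)=r/\Lambda$ on $[2r_1,r_0]$, and $\phi(r)\leq r/\Lambda$ on $[0,2r_1]$;
\item $\phi(r_1)<-1$.
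\end{itemize}
We extend $D$ by the identity. Then
\begin{equation}\label{eps}
W_0[DA,B]=\varepsilon F,\qquad\text{where }\varepsilon=W_0[D,B^*]W_0^{-1}.
\end{equation}

Since $r_0$ is small, $\varepsilon$ is supported in the coordinate annulus.
By \eqref{polar}, it is the identity for $\mu r_1\leq r\leq r_0/\mu$, and it preserves $\theta$ for $r\geq\mu r_1$.
So $\varepsilon=\varepsilon'\varepsilon''$ with disjoint supports, where $\varepsilon'$ is supported in $Z(2\mu r_1)$ and
\[
\varepsilon''(\theta,r)=(\theta,\eta_\theta(r))
\]
is the identity on $Z(r_0/\mu)$.

The arcs $\gamma_1$ and $\gamma_l$ meet the coordinate annulus in two distinct rays.
Take a smooth function $\chi(\theta)\in[0,1]$ equal to $0$ near the first ray and to $1$ near the second.
Put
\[
\varepsilon_1(\theta,r)=\bigl(\theta,\,(1-\chi(\theta))r+\chi(\theta)\eta_\theta(r)\bigr),
\qquad \varepsilon_l=\varepsilon''\varepsilon_1^{-1}.
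\]
For $i=1,l$, the map $\varepsilon_i$ is supported in a disk in $\Int P\setminus\gamma_i$.

\medskip

\noindent{\it Step 3: Cutting along the fixed arcs.}
Near each boundary circle of $P$, the map $F_i$ has the form \eqref{polar} and fixes pointwise the ray given by $\gamma_i\cup\gamma_i'$.
Lift $f$ so that it fixes the angle of this ray.
Interpolating $f$ linearly to $\id$ and $\log u$ linearly to $0$ gives an isotopy of germs which fixes the ray throughout.
By cutting off its generating vector field, we obtain a diffeomorphism which agrees with $F_i$ outside $P$ and near $\partial P$, and which fixes $\gamma_i\cup\gamma_i'$ pointwise.
It is a product of four pieces, supported in arbitrarily slight enlargements of the four collars of $L$.

Multiply $F_i$ on the left by the inverse of this diffeomorphism.
The result is supported in $\Int P$ and fixes both arcs pointwise.
By the uniqueness of tubular neighborhoods, it agrees near the arcs with a product of two pieces, supported in arbitrarily thin disks in $\Int P$ along $\gamma_i$ and $\gamma_i'$.
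What remains is supported in the annulus $\Int P\setminus(\gamma_i\cup\gamma_i')$.
Its twist number is $n_i$, because the other six pieces are isotopically trivial on $P$ when the boundary is allowed to move.

Since pieces with disjoint supports commute, we obtain $F_i=d_ic_io_i$, where:
\begin{itemize}
\item $d_i$ is the piece at $\delta_0$;
\item $c_i$ is the product of the pieces at $\delta_{j(i)}$ and along $\gamma_i$;
\item $o_i$ is the product of the other four pieces.
\end{itemize}
We take the pieces so thin that those in $c_{i+1}$ and $o_i$ are supported away from $\gamma_i$, and that $c_1$ commutes with $\varepsilon_1$.
Moving $d_l,d_{l-1},\ldots,d_2$ to the left in this order, we get
\[
F=d\cdot c_1o_1\cdots c_lo_l,
\]
where $d$ is a product of the conjugates of the $d_i$ by $F_1\cdots F_{i-1}$.
These conjugating maps are fixed elements of $G$.
So we may also assume that $d$ is supported in $Z(r_1/\lambda^2)$.

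Put $H=\varepsilon''d^{-1}F$ and $w=\varepsilon_lc_1$. Then
\begin{equation}\label{regroup}
H=w\,p_1\cdots p_l\,w^{-1},
\end{equation}
where
\[
p_1=\varepsilon_1o_1c_2,\qquad p_i=o_ic_{i+1}\quad(1<i<l),\qquad p_l=o_l\varepsilon_lc_1.
\]
Each $p_i$ is a product of at most seven pieces supported in $L$.
All of them avoid $\gamma_i$ and the closed outer collars of $\delta_0$ and $\delta_{j(i)}$.

For $j=1,2,3$, fix a right-handed Dehn twist $\tau_j\in\Diff_c(Q)$ along a curve parallel to $\delta_j$, close to $L$.
For each $i$, choose a compact pair of pants $O_i$ whose interior contains the supports of the pieces of $p_i$ and of the $\tau_j$ with $j\neq j(i)$.
Two boundary curves of $O_i$ lie in $Q$ and are parallel to these two $\delta_j$.
The third is a curve $x_i\subset\Int P$ which runs closely around $\delta_0\cup\gamma_i\cup\delta_{j(i)}$.
After shrinking the disks and annuli of the pieces, we may assume that they lie in $O_i$.
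Every annulus is then parallel to a boundary curve of $O_i$.
The class of $p_i$ in the mapping class group $\Z^3$ of $O_i$ is
\[
t_{x_i}^{n_i}\prod_{j\in\{1,2,3\}\setminus\{j(i)\}}t_{\delta_j}^{m_{ij}}
\]
for some integers $m_{ij}$. We set $m_{ij}=0$ for $j=j(i)$.

\medskip

\noindent{\it Step 4: Moving the defect into $E$.}
Put $W=H^{-1}W_0$. By \eqref{eps},
\[
K=W[DA,B]=F^{-1}d\,\varepsilon'F,
\]
which is supported in $Z(2\lambda\mu r_1)$.
The element $C$ of Lemma \ref{drag} is
\[
C=WDA=F^{-1}\,d\,(\varepsilon'')^{-1}\,W_0\,D\,A.
\]
Let $0<t\leq2\lambda\mu r_1$.
The map $W_0DA$ sends $Z(t)$ into $Z(t/(2\lambda))$, where $\varepsilon''$ is the identity.
Hence
\[
C(Z(t))\subset Z\bigl(\max\{t/2,\ r_1/\lambda\}\bigr).
\]
Furthermore, $DA$ sends $Z(r_1/\lambda)$ into $E$, where the other factors of $C$ are the identity.
So some power of $C$ carries the support of $K$ into $E$.
Lemma \ref{drag} gives $\widetilde B$ and $\widetilde K$ with
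\begin{equation}\label{half}
W_0[DA,\widetilde B]=H\widetilde K,\qquad \widetilde K\in\Diff_c(E).
\end{equation}

All the maps in \eqref{half} are supported in the open four-holed sphere $S\setminus\overline Q$.
The abelianization of its mapping class group is generated by the four boundary twists and three further twists, one for each partition of the holes into two pairs.
The only relation is the lantern relation, which says that the sum of the former equals the sum of the latter (see \cite{FM}).
The left side of \eqref{half} vanishes in this group.
By \eqref{sumn} and \eqref{regroup}, we conclude that $\widetilde K$ has twist number $-N$ and that
\begin{equation}\label{summ}
\sum_im_{ij}=-N\qquad(j=1,2,3).
\end{equation}

\medskip

\noindent{\it Step 5: Closing up.}
Put $\sigma_i=\prod_j\tau_j^{-m_{ij}}$ and $\hat p_i=p_i\sigma_i$.
Then $\hat p_i$ is a product of at most nine pieces in $O_i$, and its class there is $t_{x_i}^{n_i}$.

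Choose a pair of pants $O_i'\subset Q\setminus O_i$ with one boundary curve $x_i'$ parallel to $\delta_{j(i)}$ and another parallel to one of the other two circles $\delta_j$, $j\neq0$.
The complement of $O_i\cup O_i'$ in $S$ has three components.
One is a pair of pants which contains $E$ and is bounded by $x_i$ and $x_i'$.
The others are an annulus and a two-holed surface of genus $g-2$, and each of them joins $O_i$ to $O_i'$.
This description is symmetric in $O_i$ and $O_i'$, and it does not depend on $i$.

Define an involution $i\mapsto i^*$ of the indices.
It exchanges $1$ with $2$ and fixes $3$ if $l=3$.
It exchanges $1$ with $3$ and $2$ with $4$ if $l=4$.
In both cases $n_{i^*}=n_i$.
For $i\leq i^*$, the classification of surfaces gives $R_i\in\Diff_c(S)$, equal to the identity on $E$, with
\[
R_i(O_i,x_i)=(O_{i^*}',x_{i^*}'),\qquad R_i(O_i',x_i')=(O_{i^*},x_{i^*}).
\]
Put $q_{i^*}=R_i\hat p_i^{-1}R_i^{-1}$, and if $i<i^*$ also put $q_i=R_i^{-1}\hat p_{i^*}^{-1}R_i$.
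For every $i$, the map $q_i$ is then supported in $\Int O_i'$ and has class $t_{x_i'}^{-n_i}$ there.

Let $T_i=\hat p_iq_i$.
By construction, $T_{i^*}=R_iT_i^{-1}R_i^{-1}$ if $i<i^*$, and $T_i=[\hat p_i,R_i]$ if $i=i^*$.
Therefore
\begin{equation}\label{two}
T_1\cdots T_l=
\begin{cases}
[T_1,R_1]\,[\hat p_3,R_3] & (l=3),\\
[T_1,T_2R_1]\,[T_2,R_2] & (l=4).
\end{cases}
\end{equation}

The $p_i$ are supported in $L$, while the $\sigma_iq_i$ are supported in $Q$.
So we also have
\[
T_1\cdots T_l=p_1\cdots p_l\,\nu,\qquad\text{where }\nu=\sigma_1q_1\cdots\sigma_lq_l\in\Diff_c(Q).
\]
The map $\nu$ is a product of at most $4(2+9)=44$ pieces, and we check that Lemma \ref{count} applies to it in $Q$.
For each boundary curve of $O_i'$ other than $x_i'$, the pieces of $q_i$ parallel to it in $O_i'$ form a family with total twist number zero.
Each remaining annular piece is a factor of some $\sigma_i$, or is parallel to $x_i'$ in $O_i'$.
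We divide these into three families according to the corresponding circle $\delta_j$.
By \eqref{sumn} and \eqref{summ}, the total twist number of the $j$-th family is
\[
-\sum_im_{ij}-\sum_{i:\,j(i)=j}n_i=N-N=0.
\]
Hence $\nu$ is a product of $176\leq h-2$ commutators in $\Diff_c(Q)$.

The entries of the $h-2$ commutators on the left side of \eqref{half} are the identity on $Q$.
By \eqref{merge}, the element
\[
H\widetilde K\nu=w\,T_1\cdots T_l\,w^{-1}\,\widetilde K
\]
is therefore still a product of $h-2$ commutators.
Multiply it on the left by $w(T_1\cdots T_l)^{-1}w^{-1}$.
By \eqref{two}, this factor is a product of two commutators whose entries are the identity on $E$.
We obtain the required factorization of $\widetilde K$. \hfill$\square$

\medskip

\noindent{\it (Proof of Theorem \ref{main3})}:
Let $M=\Sigma_{g,1}$.
By Theorem \ref{main2} (a), we may assume that $N=|e(\rho)|$ is positive.
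By the Milnor--Wood inequality, $N\leq2h-2$.
Take $A_i,B_i$ and $k$ as in Lemma \ref{collar}. The twist number of $k$ is $\pm N$.

Identify $S$ with $U_1$ and take $A_i',B_i'$ as in Proposition \ref{factor}.
Put $K'=\prod_i[A_i',B_i']$.
Using an orientation-reversing identification if necessary, we may assume that $k$ and $K'$ have opposite twist numbers.
Since all the $A_i,B_i$ are the identity on $U_1$, we have
\[
\prod_{i=1}^h[A_iA_i',\,B_iB_i']=kK'.
\]
The right side is supported in the open annulus $\Omega=E\cup(\partial M\times[1,2))$ and has twist number zero.
By Lemma \ref{bip},
\[
(kK')^{-1}=[y_1,z_1][y_2,z_2]\qquad\text{with }y_i,z_i\in\Diff_c(\Omega).
\]
For $i=1,2$, the maps $A_iA_i'$ and $B_iB_i'$ are the identity on $\Omega$.
Multiply them by $y_i$ and $z_i$, respectively.
By \eqref{merge}, the product of the $h$ commutators becomes the identity.
The resulting action of $\Gamma_h$ on $M$ restricts to $\rho$ on the boundary. \hfill$\square$

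\begin{rem}
The hypothesis $g\geq2$ cannot be weakened to $g\geq1$.
If $\rho$ extends to $\Sigma_{g,1}$, then $t_\rho$ is a product of commutators in the mapping class group of $\Sigma_{g,1}$.
For $g=1$, the boundary twist has infinite order in the abelianization of this group \cite{FM}, so $e(\rho)=0$.
Conversely, Theorem \ref{main2} (a) shows that this condition is sufficient for $h\geq2$.
Thus, for $h\geq180$, a homomorphism $\rho:\Gamma_h\to\Diff_0(S^1)$ extends smoothly to $\Sigma_{g,1}$ if and only if $g\neq1$ or $e(\rho)=0$.
\end{rem}

\end{document}
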